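# The bootstrap beyond the Gaussian barrier: the optimal dimension for maxima of sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gaussian approximation to the maximum coordinate of a sum of $n$ random vectors in $\mathbb R^d$ can fail once $\log d\gg n^{1/3}$. The known joint bootstrap approximations stop at the same barrier. We show that Efron's bootstrap and the third-moment-matching wild bootstrap work up to $\log d\approx n^{1/2}$, and that no method works beyond this. For sub-Gaussian vectors with arbitrary covariance, the error is $\log d/\sqrt n$ up to powers of $\log n$, which is minimax optimal. The proof develops the covariance bracketing idea of Spokoiny and Willrich.

## 1. The problem and the results

Let $X,X_1,\dots,X_n$ be i.i.d. centered vectors in $\mathbb R^d$, with $n,d\ge2$ and positive coordinate variances. Put
$$W=n^{-1/2}\sum_i X_i,\qquad W^*=n^{-1/2}\sum_i w_iX_i .$$
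The weights are independent of the data and are of one of two kinds.

* **Efron's bootstrap:** $w_i=N_i-1$, where $(N_i)$ is multinomial $(n;1/n,\dots,1/n)$.
* **Wild bootstrap:** $w_i=e_i-\bar e$, where the $e_i$ are i.i.d. and bounded, with $Ee_i=0$ and $Ee_i^2=Ee_i^3=1$. Mammen's multipliers are an example.

Write $P^*,E^*$ for probability and expectation given the data. We ask how large $d$ can be if $\max_jW_j^*$ is to estimate the law of $\max_jW_j$ consistently.

### Previous results

Chernozhukov, Chetverikov and Kato [2] proved consistency when $\log^7(dn)=o(n)$. Deng and Zhang [6] reduced the exponent to 5 by matching third moments, with the aim of going beyond Gaussian approximation. The Gaussian approximation was then shown to reach the same exponent; see [3].

Chernozhukov, Chetverikov and Koike [5] obtained the rate $(\log d)^{3/2}n^{-1/2}\log n$ for both approximations, for bounded data with non-degenerate covariance. For unrestricted covariance, following [9, 10]:

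* Lopes and Masini [12] proved the rate $\log^3(dn)\,n^{-1/2}\log n$ for the Gaussian approximation and the Gaussian multiplier bootstrap.
* Chernozhukov, Chetverikov, Kato and Koike [4] proved the sharp Gaussian rate $(\log d)^{3/2}n^{-1/2}$, up to powers of $\log n$.

All these bounds, and Koike's higher-order expansions [11], need $\log d=o(n^{1/3})$.

For the Gaussian approximation this barrier is real [8, 5]. Take i.i.d. bounded coordinates with unit variance and positive skewness, and choose $t$ with $d(1-\Phi(t))=1$. If $n^{1/3}\ll\log d\ll n^{1/2}$, Cramér's theorem gives $P(\max_j W_j\le t)\to0$, while the Gaussian probability tends to $1/e$.

Fan, Hall and Yao [7] reached $\log d=o(\sqrt n)$ by calibrating each coordinate separately, which does not estimate the joint law. To my knowledge, it has remained open whether the bootstrap of the maximum of dependent coordinates passes the barrier, and where it stops.

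### New results

The conditions below refer to the standardized coordinates, whose covariance is $\Sigma$. The statistician need not know the variances. Let $K\ge1$.

**(A)** $Ee^{\langle v,X\rangle}\le e^{K^2v^\top\Sigma v/2}$ for all $v$. The matrix $\Sigma$ is arbitrary and may be singular.

**(B)** Each coordinate satisfies $Ee^{|X^{(j)}|/K}\le2$, and $|\Sigma_{jk}|\le1-1/K$ for $j\ne k$.

The skewed example above satisfies both conditions. Constants depend only on $K$ and the multiplier law.

**Theorem 1.** Assume (A). For each rectangle $A$, with probability at least $1-n^{-3}$,
$$|P^*(W^*\in A)-P(W\in A)|\le C\Delta_n,\qquad \Delta_n=\frac{\log(dn)\,(\log n)^{\gamma}}{\sqrt n}.$$
Here $\gamma=2$ for the wild bootstrap and $\gamma=5$ for Efron's.

**Theorem 2.** Assume (B). For each rectangle $A$,
$$E|P^*(W^*\in A)-P(W\in A)|\le C\big(\log(dn)/\sqrt n\big)^{1/3}.$$

**Corollary.** Let $T$ be $\max_ja_jW_j$ or $\max_ja_j|W_j|$, with fixed $a_j>0$. Let $T^*$ be its bootstrap version, with conditional $(1-\alpha)$-quantile $\hat c$. Consider
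$$\sup_r|P^*(T^*\le r)-P(T\le r)|\quad\text{and}\quad|P(T\le\hat c)-(1-\alpha)|.$$
Under (A), both are at most $C\Delta_n$, the first with probability at least $1-2n^{-2}$. Under (B), both tend to zero, the first in probability, whenever $\log d=o(\sqrt n)$.

**Theorem 3 (optimality).**

1. For large $n$, there are a number $t$ and two laws satisfying (A) and (B), with an absolute $K$, such that the following holds. Under one of the two laws, any given estimator of $P(\max_jW_j\le t)$ errs by at least $c\min\{1,\log d/\sqrt n\}$ with probability at least $1/4$.
2. If the coordinates are only assumed to be individually sub-Gaussian, Efron's bootstrap can be inconsistent when $n^{1/3}\ll\log d\ll n^{1/2}$.

So $\log d=o(\sqrt n)$ is the exact threshold under (B). Under (A), the threshold and the rate are optimal up to powers of $\log n$. The rate in Theorem 2 is not claimed to be optimal. The results concern a given rectangle or a nested family of rectangles, as needed for critical values. They do not bound the supremum over all rectangles at once.

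### The idea

To calibrate Lepski's method, Spokoiny and Willrich [15, Appendix B] bracket the random bootstrap covariance between deterministic multiples of the true covariance. They then apply a monotone Gaussian comparison.

A matrix bracket is impossible when the rank of $\Sigma$ exceeds $n$. A bracket on pairwise increments, which also appears in [12], remains possible. We use the fact that it holds, with constant factors, even on blocks of about $\log d$ observations. This lets us add Gaussian noise with covariance $s\Sigma$ to the unnormalized bootstrap sum while raising its maximum by only about $s\sqrt{\log d/n}$. The usual bound is $\sqrt{s\log d}$. This cheap smoothing makes a fourth-order Lindeberg argument effective.

## 2. Preliminaries

Set
$$\ell=\log n,\qquad L=\log(dn),\qquad\kappa=\sqrt{L/n},\qquad M(y)=\max_jy_j.$$
We may assume that $n$ is large and $L\le\sqrt n$, since otherwise Theorems 1 and 2 are trivial. Throughout, $Z\sim N(0,\Sigma)$ is independent of everything else, and $\|\cdot\|_q$ is the $L^q$ norm.

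Standardize the coordinates, replace $X$ by $(X,-X)$, and drop infinite thresholds. It then suffices to treat the events $\{M(S-t)\le r\}$ and $\{M(S^*-t)\le r\}$, where $S=\sum X_i$, $S^*=\sum w_iX_i$ and $t\in\mathbb R^d$. The correlation condition in (B) becomes $\Sigma_{jk}\le1-1/K$. Non-closed rectangles follow by monotone limits.

Besides standard concentration inequalities and Prékopa's theorem, we use four results.

* **Nazarov [13].** $P(Z\le y+h\mathbf 1)-P(Z\le y)\le h(\sqrt{2\log d}+2)$.
* **Sudakov–Fernique [17].** If centered Gaussian vectors satisfy $E(G_j-G_k)^2\le E(G_j'-G_k')^2$ for all $j,k$, then $EM(y+G)\le EM(y+G')$ for all $y$.
* **Sub-Gaussian comparison [16].** Under (A), $E\phi(X)\le E\phi(CKZ)$ for every convex $\phi$, with $C$ absolute.
* **Rio [14].** Martingale differences satisfy $\|\sum Q_i\|_q^2\le q\sum\|Q_i\|_q^2$ for $q\ge2$.

### The weights

Let $b=\ell$ for Efron's bootstrap and $b=2\|e_1\|_\infty$ for the wild bootstrap. Put $(\nu_1,\nu_2,\nu_3)=(0,1,1)$. With probability at least $1-1/n$,
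$$\max_i|w_i|\le b,\qquad\Big|n^{-1}\sum_i w_i^p-\nu_p\Big|\lesssim b^3\sqrt{\ell/n}\quad(p=1,2,3).$$
For the wild bootstrap this follows from Hoeffding's inequality. For Efron's, use $P(N_i\ge m)\le1/m!$, $Ew_i^p=\nu_p+O(1/n)$, and bounded differences for $\sum_i(\min(N_i,\ell)-1)^p$.

We condition the weights on this event. This preserves exchangeability and changes $P^*$ by at most $1/n$.

Write $k=n-i+1$ and $\mu_{i,p}=k^{-1}\sum_{l\ge i}w_l^p$. Then $\mu_{i,p}=E[w_i^p\mid\mathcal G_i]$, where $\mathcal G_i$ is generated by the multiset of weights and by $w_1,\dots,w_{i-1}$. Hoeffding's inequality for sampling without replacement gives, with probability at least $1-n^{-20}$,
$$|\mu_{i,p}-\nu_p|\lesssim b^3\sqrt{\ell/k}\quad\text{for all }i\text{ and }p\le3.\tag{1}$$
The Efron–Stein inequality and the variance formula for sampling without replacement give
$$Ew_1^8\lesssim1,\qquad E(\mu_{i,p}-\nu_p)^2\lesssim1/k.\tag{2}$$
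Conditioning on the event above at most doubles these expectations.

Put $c_l=w_{2l-1}-w_{2l}$ for $l\le n/4$. On (1), $E[c_l^2\mid\mathcal G_{2l}]\ge\mu_{2l,2}-\mu_{2l,1}^2\ge1/2$. By Azuma's inequality, with probability at least $1-2n^{-20}$,
$$n/10\le\sum_l c_l^2\le4n.\tag{3}$$

Every argument will also be run in the *real world*, meaning $w_i\equiv1$ and $E^*=E$.

Call a random vector *long* if it equals $\sum_{l\le i}w_lX_l+y'$, where $i\ge n/2$ and $y'$ is integrable and independent of the data and weights. A long vector has a representation
$$U+V,\qquad V=\sum_{l\le n/4}\varepsilon_lD_l,\qquad D_l=|c_l|\xi_l.\tag{4}$$
Here the $\xi_l$ are i.i.d. copies of $(X_1-X_2)/2$, independent of $c$. The $\varepsilon_l$ are i.i.d. symmetric signs, independent of $(U,c,\xi)$.

For the bootstrap, take $\xi_l=(X_{2l-1}-X_{2l})/2$ and let $\varepsilon_l$ record the order of $w_{2l-1},w_{2l}$, breaking ties at random. In the real world, swap $X_l$ at random with an independent copy, and take $c_l=1$.

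## 3. Smoothing by bracketing

Sections 3–5 assume (A). Put $s_0=C_0b^2\ell L$, with $C_0$ a large constant.

**Lemma 1.** On a data event $\Omega_0$ of probability at least $1-n^{-7}$, every long $y$ satisfies
$$E^*\big[M(y+\sqrt{s_0}Z)-M(y)\big]\lesssim\ell s_0\kappa .$$
The same inequality holds in the real world.

*Proof.* Fix $c$ satisfying (3), and put $\tau^2=30\ell$. Partition $\{l\le n/4\}$ into $\beta\gtrsim n/(\ell s_0)$ blocks $I$, each of mass $m_I=\sum_Ic_l^2\ge4\tau^2s_0$.

Let $v$ be a coordinate vector or a difference of two coordinate vectors. By Bernstein's inequality, the bracket
$$\tfrac14m_I\,v^\top\Sigma v\le\sum_{l\in I}\langle v,D_l\rangle^2\le m_I\,v^\top\Sigma v\tag{5}$$
fails with probability at most $2e^{-m_I/(Cb^2)}$. So (3) and all the brackets (5) hold with probability at least $1-n^{-10}$. Condition on $(U,c,\xi)$ in this event.

Let $V_I=\sum_I\varepsilon_lD_l$, and let the $g_l$ be i.i.d. standard normal. For every $x$,
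$$EM(x+\sqrt{s_0}Z)\le EM\Big(x+\tau^{-1}\sum_Ig_lD_l\Big)\le EM(x+V_I)+n^{-10}.$$
The first step is Sudakov–Fernique. For the second, clip $g_l/\tau$ to $[-1,1]$. This costs at most $Cn^{3/2}e^{-\tau^2/2}$, because $\|D_l\|_\infty\le2\sqrt n$. The clipped variable is dominated by $\varepsilon_l$ in convex order.

Apply this with $x=U+V-V_I$ and average over the blocks. By convexity of $M$,
$$EM(U+V-V/\beta+\sqrt{s_0}Z)\le EM(U+V)+n^{-10}.$$
The upper bracket gives $E\|V\|_\infty\lesssim\sqrt{nL}$. Hence $E\|V\|_\infty/\beta\lesssim\ell s_0\kappa$, which proves the bound on the good event.

On the exceptional event, the conditional gain is at most $\sqrt{s_0}E\|Z\|_\infty\le n$. Let $\Omega_0$ be the set of data for which the exceptional event has $P^*$-probability at most $n^{-3}$. Markov's inequality finishes the proof. ∎

## 4. A Taylor expansion for arbitrary covariance

Assume for now that $\Sigma$ is invertible. No constant will depend on its eigenvalues. Throughout this section, $s_0\le s\le2n$ and $2\le q\le10\ell$. Define
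$$F_s(y)=P(y+\sqrt sZ\le0),\qquad f_j=-\partial_jF_s,\qquad f_{jk}=\partial_j\partial_kF_s\quad(j\ne k).$$
We add a superscript $s$ when needed. Log-concavity of the $f_j$ is used for third-order estimates in [12], building on [10]. We also need the $f_{jk}$, and finite rather than infinitesimal steps.

### One face

Let $f$ be one of the functions $f_j,f_{jk}$. It is the integral of the $N(y,s\Sigma)$ density over a face of the negative orthant. So $f$ is log-concave by Prékopa's theorem, and $f(y)e^{y^\top\Sigma^{-1}y/2s}$ is a Laplace transform. It follows that
$$0\preceq-\nabla^2\log f\preceq\Sigma^{-1}/s.$$
Also $Ef^s(y+\sqrt uZ)=f^{s+u}(y)$.

The function $f$ is bounded by the marginal density of $\sqrt sZ_j$ at $-y_j$, or of $\sqrt s(Z_j,Z_k)$ at $-(y_j,y_k)$. Let $\bar f$ be the maximum of that density. Put
$$\mathfrak e_f=(dn)^{-20}\bar f^{3/4}f^{1/4},\qquad \mathcal D_hf(y)=f(y+h)-f(y)-\langle\nabla f(y),h\rangle.$$
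Fix $u=Cb^2$ such that $\sqrt uZ$ dominates $\tau X$ in convex order whenever $|\tau|\le b$.

**Lemma 2.** At every $y$, and for $|\tau|\le b$,
$$\|\langle\nabla f,X\rangle\|_{2q}\lesssim f+\mathfrak e_f,$$
$$\|\mathcal D_{\tau X}f\|_{2q}\le C(f^s-f^{s+u})+C'\Big(\frac{qb^2L}{s}f+\mathfrak e_f\Big).$$

*Proof.* Put $\theta=\nabla\log f(y)$ and $\chi=\log(\bar f/f(y))$. Evaluating $\log f\le\log\bar f$ at $y+s\Sigma\theta$ and using the Hessian bound gives $\theta^\top\Sigma\theta\le2\chi/s$. Write
$$f(y+h)=f(y)e^{\langle\theta,h\rangle-B(h)},$$
where $B\ge0$ is convex.

*Case $\chi>80L$.* Both norms, and also $f^{s+u}$, are at most
$$Cfe^{Cqb^2\theta^\top\Sigma\theta}\le Cfe^{\chi/2}\le C\mathfrak e_f.$$

*Case $\chi\le80L$.* Now $qb^2\theta^\top\Sigma\theta\lesssim qb^2L/s$ is small, which gives the first claim.

Since $B\ge0$ and $\nabla^2B\preceq\Sigma^{-1}/s$, we have $\nabla B^\top\Sigma\nabla B\le2B/s$. Thus $g\mapsto B(\sqrt u\,\Sigma^{1/2}g)^{1/2}$ is $\sqrt{u/2s}$-Lipschitz. Let $B_0$ be a median of $B(\sqrt uZ)$. Convex domination, applied to $B^{4q}$, and Gaussian concentration give
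$$\|B(\tau X)\|_{4q}\le\|B(\sqrt uZ)\|_{4q}\lesssim B_0+qu/s.$$
Moreover,
$$|\mathcal D_hf|\le f\big[e^{\langle\theta,h\rangle}-1-\langle\theta,h\rangle+e^{\langle\theta,h\rangle}\min(B(h),1)\big].$$
By Cauchy–Schwarz, $\|\mathcal D_{\tau X}f\|_{2q}\lesssim f\,[qb^2L/s+\min(B_0,1)]$.

With probability at least $1/4$, both $B(\sqrt uZ)\ge B_0$ and $\langle\theta,\sqrt uZ\rangle\ge-2$. Therefore
$$f\min(B_0,1)\lesssim f\,E\big[e^{\langle\theta,\sqrt uZ\rangle}(1-e^{-B(\sqrt uZ)})\big]=fe^{u\theta^\top\Sigma\theta/2}-f^{s+u}.$$
Since $e^{u\theta^\top\Sigma\theta/2}-1\lesssim b^2L/s$, the second claim follows. ∎

The signed term $f^s-f^{s+u}$ will be controlled only after summing over faces.

### Sums over faces

Define
$$p_s(y)=\sum_jf_j(y),\qquad\Phi_s(y)=\sum_{j<k}2(1-\Sigma_{jk})\int f_{jk}(y-m\mathbf 1)\,dm.$$
The function $m\mapsto p_s(y-m\mathbf 1)$ is the density of $M(y+\sqrt sZ)$.

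Let $h_s(y)=EM(y+\sqrt sZ)$. Its partial derivatives $\partial_jh_s=\int f_j(y-m\mathbf 1)\,dm$ sum to one. Hence $2\partial_sh_s=\operatorname{tr}(\Sigma\nabla^2h_s)=\Phi_s$. So the convex function $\sigma\mapsto EM(y+\sigma Z)$ has derivative $\sigma\Phi_{\sigma^2}(y)$, which is nondecreasing and at most $E\|Z\|_\infty$. This yields
$$\Phi_s-\Phi_{s+u}\le\frac us\Phi_s,\qquad\Phi_s\lesssim\sqrt{L/s},\qquad s_0\Phi_s\le3(h_{s+s_0}-h_s).\tag{6}$$

**Lemma 3.** Put $\Lambda_s(y)=F_s(y-\sqrt{s/L}\,\mathbf 1)-F_s(y)+n^{-20}$. Then
$$-\partial_sp_s\lesssim(L/s)^{3/2}\Lambda_s,\qquad\|\nabla^pF_s[X^{\otimes p}]\|_q\lesssim q(L/s)\Lambda_s\quad(p=2,3).$$

*Proof.* Write $Z_j=\langle v_j,g\rangle$, with $g$ standard Gaussian and $|v_j|=1$. Put $z=-y/\sqrt s$, $\alpha_j=\sqrt sf_j$ and $\alpha_{jk}=sf_{jk}$. Abbreviate $\rho=\Sigma_{jk}$.

The polyhedron $\mathcal P=\{x:\langle v_j,x\rangle\le z_j\ \forall j\}$ has Gaussian measure $F_s(y)$. Its facets have Gaussian surface measures $\alpha_j$. Its faces of codimension two have measures $\Gamma_{jk}=\alpha_{jk}\sqrt{1-\rho^2}$. Let $R_{jk}$ be the distance from the origin to the affine hull of such a face.

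We use the outer-cone argument of [13, 9]. Attach to each face its outer normal cone, cut off at length $L^{-1/2}$. Up to null sets, the resulting regions are disjoint, since the nearest point of $\mathcal P$ identifies the face. They lie in a shell of measure at most $\Lambda_s$.

If $|z_j|\le10\sqrt L$, the region over facet $j$ has measure $\gtrsim\alpha_j/\sqrt L$. If $R_{jk}\le10\sqrt L$, the region over face $jk$ has measure $\gtrsim\Gamma_{jk}\arccos(\rho)/L$. The remaining faces are negligible, because $\alpha_j\le e^{-z_j^2/2}$ and $\Gamma_{jk}\le e^{-R_{jk}^2/2}$. Consequently
$$\sum_j(\sqrt L+|z_j|)\alpha_j+\sum_{j<k}\Big(1+\frac{R_{jk}}{\sqrt L}\Big)\sqrt{1-\rho}\;\Gamma_{jk}\lesssim L\Lambda_s.\tag{7}$$

The density $\varphi$ of $Z$ satisfies $\sum_k\Sigma_{jk}\partial_k\varphi=-z_j\varphi$. Integrating gives
$$\partial\alpha_j/\partial z_j=-z_j\alpha_j-\sum_{k\ne j}\Sigma_{jk}\alpha_{jk},\qquad \partial\alpha_j/\partial z_k=\alpha_{jk}\quad(k\ne j).$$
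It follows that
$$-2s^{3/2}\partial_sp_s=\sum_j(1-z_j^2)\alpha_j+\sum_{j<k}(1-\rho)(z_j+z_k)\alpha_{jk}.$$
Since $|z_j+z_k|\le R_{jk}\sqrt{2(1+\rho)}$, the first claim follows from (7).

The same identities give
$$s\nabla^2F_s[x,x]=-\sum_jz_jx_j^2\alpha_j+\sum_{j<k}c_{jk}(x)\alpha_{jk},\tag{8}$$
where
$$c_{jk}(x)=\tfrac{1-\rho}2(x_j+x_k)^2-\tfrac{1+\rho}2(x_j-x_k)^2.$$
By (A), $\|c_{jk}(X)\|_{2q}\lesssim q(1-\rho^2)$. Now (7) gives the case $p=2$.

For $p=3$, differentiate (8) in the direction $x$. Differentiating $z_j$ produces $\sum_jx_j^3\alpha_j/\sqrt s$, whose norm at $x=X$ is $\lesssim q\sum_j\alpha_j$. For the other terms, use Cauchy–Schwarz and the first part of Lemma 2. We obtain the same bound as for $p=2$, plus the terms $\mathfrak e_f$. Those total $O(qn^{-20})$, because
$$\sqrt s\,\mathfrak e_{f_j}\le(dn)^{-20}e^{-z_j^2/8},\qquad(1-\rho^2)s\,\mathfrak e_{f_{jk}}\le(dn)^{-20}.\qquad∎$$

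### The expansion

Let $\delta=\lambda b^3\ell^2\sqrt L$, with $\lambda\ge1$ to be chosen. Implied constants do not depend on $\lambda$. Let $\eta$ be an independent standard logistic variable, and let $\omega$ be the density of $\delta\eta$. Then $\omega\le1/\delta$ and $|\omega'|\le\omega/\delta$. Set
$$\Psi(y)=\Psi_{s,r}(y)=P\big(M(y+\sqrt sZ)\le r+\delta\eta\big)=\int\omega(m-r)F_s(y-m\mathbf 1)\,dm.$$
Let $T_p(y,h)=\nabla^p\Psi(y)[h^{\otimes p}]/p!$, and write
$$\Psi(y+h)=\Psi(y)+\sum_{p=1}^3T_p(y,h)+\mathrm{Rem}(y,h).$$

**Proposition 4.** Let $y$ be a random vector with $\sup_rE\omega(M(y+\sqrt sZ)-r)\le a$, where $a\ge1/n$. Take norms over $X$ for fixed $y$. Then
$$E_y\|T_1(y,X)\|_q\lesssim\sqrt q\,a,\qquad E_y\|T_p(y,X)\|_q\lesssim q\sqrt{L/s}\;a\quad(p=2,3).$$
If also $E\Phi_s(y)\le\ell a$, then
$$E_y\sup_{|\tau|\le b}\|\mathrm{Rem}(y,\tau X)\|_q\lesssim\frac{q^2b^4\ell L}{\delta s}\,a.$$

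*Proof.* The hypothesis says that $E\int\omega(m-r)p_s(y-m\mathbf 1)\,dm\le a$. This gives the bound on $T_1$.

For $s'\in[s,s+u]$, the hypothesis holds with $Ca$ in place of $a$, since $Ee^{\sqrt u\|Z\|_\infty/\delta}\lesssim1$. As $\partial_rE\Psi_{s',r}(y)=E\omega(M(y+\sqrt{s'}Z)-r)$, we get
$$E\int\omega(m-r)\Lambda_{s'}(y-m\mathbf 1)\,dm\lesssim\sqrt{s/L}\;a.$$
Lemma 3 now gives the bounds on $T_2$ and $T_3$, and also
$$E\int\omega(m-r)(p_s-p_{s+u})(y-m\mathbf 1)\,dm\lesssim uLa/s.\tag{9}$$

For the remainder, we use a second form of the Hessian:
$$\nabla^2F_s[x,x]=\sum_jx_j^2\,\partial_j\sum_k\partial_kF_s-\sum_{j<k}(x_j-x_k)^2f_{jk}.$$
Integrate by parts in $m$. With the face functions evaluated at $y-m\mathbf 1$,
$$\nabla^2\Psi(y)[x,x]=-\int\Big[\omega'(m-r)\sum_jx_j^2f_j+\omega(m-r)\sum_{j<k}(x_j-x_k)^2f_{jk}\Big]dm.$$
By Taylor's formula, $\mathrm{Rem}(y,\tau x)$ is obtained by replacing each $f$ here by $\mathcal D_{v\tau x}f$ and integrating against $\tau^2(1-v)\,dv$ on $[0,1]$.

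Use $|\omega'|\le\omega/\delta$ in the first sum and $\omega\le1/\delta$ in the second. At $x=X$, the $L^{2q}$ norms of $x_j^2$ and $(x_j-x_k)^2$ are $O(q)$ and $O(q(1-\Sigma_{jk}))$. Cauchy–Schwarz and Lemma 2 therefore bound $\|\mathrm{Rem}(y,\tau X)\|_q$ by $Cqb^2/\delta$ times
$$\int\omega(m-r)\Big[p_s-p_{s+u}+\frac{Cqb^2L}sp_s\Big]dm+\Big[\Phi_s-\Phi_{s+u}+\frac{Cqb^2L}s\Phi_s\Big]+Cn^{-20}.$$
The last term collects the $\mathfrak e_f$. Indeed,
$$f_{jk}(y-m\mathbf 1)\le\bar f\exp\Big(-\frac{(y_j+y_k-2m)^2}{4s(1+\Sigma_{jk})}\Big),$$
so $(1-\Sigma_{jk})\int\mathfrak e_{f_{jk}}\,dm\lesssim(dn)^{-20}$. Taking expectations and using (6) and (9) completes the proof. ∎

## 5. Proof of Theorem 1

**Hybrids.** As in [10], we pass through a proxy with a Gaussian component. Let the $Y_l$ be i.i.d. copies of
$$Y=Z/\sqrt2+\zeta X',$$
independent of the data and weights. Here $X'$ is a copy of $X$, $\zeta$ equals $2$ with probability $1/8$ and $0$ otherwise, and $Z,\zeta,X'$ are independent. The first three moment tensors of $Y$ and $X$ agree. Also $Y$ satisfies (A) with constant $3K$, so Proposition 4 applies to both.

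Put
$$H_i=-t+\sum_{l\le i}w_lX_l+\sum_{l>i}Y_l+\sqrt{s_0}Z,\qquad G_i(r)=P^*(M(H_i)\le r+\delta\eta).$$
The function $G_0$ is deterministic and is the same in both worlds. Nazarov's inequality gives $G_0'\lesssim\kappa$.

Let $G$ be any distribution function convolved with $\omega$. Then $\log G'$ is $1/\delta$-Lipschitz, so $G'(r)\le(e/\delta)(G(r+\delta)-G(r))$. Hence
$$\|G'\|_\infty\lesssim\kappa+\|G-G_0\|_\infty/\delta.\tag{10}$$

Set $s_i=s_0+(n-i)/2$, so that $s_i\gtrsim k=n-i+1$. Define
$$y_i=-t+\sum_{l<i}w_lX_l+\sum_{l>i}\zeta_lX_l',\qquad a_i=\sup_rE^*\omega(M(y_i+\sqrt{s_i}Z)-r).$$
Under $P^*$, $H_{i-1}$ has the law of $y_i+\sqrt{s_i}Z+Y_i$. Since $P(\|Y_i\|_\infty\le\delta)\ge1/2$, we have $a_i\le2e\|G_{i-1}'\|_\infty$.

On $\Omega_0$ we also have $E^*\Phi_{s_i}(y_i)\lesssim\ell\kappa$. When $y_i$ is long, this follows from Lemma 1 and the third bound in (6). Otherwise $s_i\gtrsim n$, and the second bound in (6) applies.

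Consider the event
$$\mathcal E_i=\{a_i\le C_1\kappa,\ \ E^*\Phi_{s_i}(y_i)\le C_1\ell\kappa\},$$
which depends only on $X_1,\dots,X_{i-1}$. By (10), we can fix $C_1$ independently of $\lambda$ so that
$$\Omega_0\cap\{\|G_{i-1}-G_0\|_\infty\le2\delta\kappa\}\subset\mathcal E_i.\tag{11}$$

**One step.** Fix $r$ and take $\Psi=\Psi_{s_i,r}$. Put $\bar T_p(y)=ET_p(y,X)=ET_p(y,Y)$, and note that $\bar T_1=0$. Conditioning the weights on $\mathcal G_i$ gives
$$G_i(r)-G_{i-1}(r)=E^*[\Psi(y_i+w_iX_i)-\Psi(y_i+Y_i)]=Q_i+R_i,\tag{12}$$
where
$$Q_i=\sum_{p=1}^3E^*\big[\mu_{i,p}\big(T_p(y_i,X_i)-\bar T_p(y_i)\big)\big],$$
$$R_i=\sum_{p=2}^3E^*[(\mu_{i,p}-1)\bar T_p(y_i)]+E^*[\mathrm{Rem}(y_i,w_iX_i)-\mathrm{Rem}(y_i,Y_i)].$$
The $Q_i$ are martingale differences with respect to the data.

Take $q=10\ell$. Apply Minkowski's inequality, (1) and Proposition 4, conditionally on $X_1,\dots,X_{i-1}$. For the terms $\bar T_p$, use the proposition with exponent 2. We obtain
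$$\|1_{\mathcal E_i}Q_i\|_q\lesssim b^3\ell\sqrt{L/k}\;\kappa,\qquad\|1_{\mathcal E_i}R_i\|_q\lesssim\Big(b^3\sqrt{\ell L}+\frac{b^4\ell^3L}\delta\Big)\frac\kappa k.$$
The failure of (1) contributes negligibly, because Proposition 4 with $a=1$ gives $\|T_p(y,X)\|_q\lesssim q$ for every fixed $y$.

**Induction.** Rio's inequality and $\sum_k1/k\lesssim\ell$ give, for every $i$,
$$\Big\|\sum_{l\le i}1_{\mathcal E_l}(Q_l+R_l)\Big\|_q\lesssim\Big(b^3\ell^2\sqrt L+\frac{b^4\ell^4L}\delta\Big)\kappa\lesssim\frac{\delta\kappa}\lambda.$$
Fix $\lambda$ so that this norm is at most $\delta\kappa/e$. By Markov's inequality, with probability at least $1-n^{-8}$, these sums are bounded in absolute value by $\delta\kappa$ for all $i\le n$ and all $r=G_0^{-1}(j/n)$, $0<j<n$.

Work on this event and on $\Omega_0$. If $\mathcal E_1,\dots,\mathcal E_i$ hold, monotonicity in $r$ gives
$$\|G_i-G_0\|_\infty\le\delta\kappa+1/n\le2\delta\kappa.$$
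By (11), $\mathcal E_{i+1}$ then holds. Induction yields $\|G_n-G_0\|_\infty\le2\delta\kappa$.

**Removing the smoothing.** Let $y=S^*-t$, let $J$ be its first maximizing index, and put $G(r)=P^*(M(y)\le r+\delta\eta)$. Write
$$M(y+\sqrt{s_0}Z)=M(y)+\sqrt{s_0}Z_J+\Xi.$$
Here $Z_J$ is standard normal and independent of $y$, and $\Xi\ge0$. Lemma 1 gives $E^*\Xi\lesssim\ell s_0\kappa$. Therefore
$$\|G-G_n\|_\infty\le\sqrt{s_0}\,\|G'\|_\infty+C\ell s_0\kappa/\delta.$$
Since $\ell s_0=o(\delta^2)$, (10) now gives $\|G-G_0\|_\infty\lesssim\delta\kappa$ and $G'\lesssim\kappa$.

The logistic law satisfies $|1\{m\le r\}-P(m\le r+\delta\eta)|\le2\delta\,\omega(m-r)$. Hence
$$\sup_r|P^*(M(S^*-t)\le r)-G_0(r)|\lesssim\delta\kappa=\lambda b^3\ell^2L/\sqrt n.\tag{13}$$

In the real world, the Taylor polynomials in (12) cancel exactly and only the remainders are left. The same induction, now deterministic, proves (13) for $P(M(S-t)\le r)$. Subtracting proves the theorem for invertible $\Sigma$, uniformly in $r$.

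For singular $\Sigma$, apply this to $(X_i+\epsilon g_i)/\sqrt{1+\epsilon^2}$, with $g_i$ i.i.d. standard Gaussian vectors. These satisfy (A) with the same $K$. As $\epsilon\to0$, the true law converges weakly, and so does the bootstrap law almost surely. The Kolmogorov distance is lower semicontinuous under weak convergence, so Fatou's lemma completes the proof. ∎

## 6. Proofs of Theorem 2 and the Corollary

Assume (B). Now take $\delta=n^{1/3}L^{-1/6}$, so that $n^{1/4}\le\delta\le n^{1/3}$ and
$$\epsilon:=\sqrt n/\delta^2=\delta\kappa=(L/\sqrt n)^{1/3}.$$
In place of $\Psi$, use
$$\psi_r(y)=\Big(1+\sum_je^{(y_j-r)/\delta}\Big)^{-1}.$$

**Comparison.** Put $y_0=r$ and $h_0=0$. Let $\langle\cdot\rangle$ denote the average over $j\in\{0,\dots,d\}$ with weights proportional to $e^{y_j/\delta}$. Then $\psi_r(y+vh)=\psi_r(y)/\langle e^{vh_j/\delta}\rangle$. Differentiating, and then using Hölder's and Jensen's inequalities, gives for $p\le4$
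$$|\partial_v^p\psi_r(y+vh)|\lesssim\delta^{-p}\frac{\langle|h_j|^pe^{vh_j/\delta}\rangle}{\langle e^{vh_j/\delta}\rangle}\le\delta^{-p}\big\langle|h_j|^pe^{v(h_j-\langle h\rangle)/\delta}\big\rangle.$$
The coordinates of $X$ and their convex combinations are sub-exponential, and $b=o(\delta)$. So, uniformly in $y$ and $|\tau|\le b$,
$$\|T_p(y,X)\|_2\lesssim\delta^{-p},\qquad E|\mathrm{Rem}(y,\tau X)|\lesssim\tau^4\delta^{-4}.$$
The same bounds hold for $Y$.

Use (12) with $y_i=-t+\sum_{l<i}w_lX_l+\sum_{l>i}Y_l$ and $G_0(r)=E\psi_r(\sum_lY_l-t)$. By (2),
$$\|Q_i\|_2\lesssim k^{-1/2}\delta^{-1}+\delta^{-2},\qquad E|R_i|\lesssim k^{-1/2}\delta^{-2}+\delta^{-4}.$$
The $Q_i$ are orthogonal. Summing gives, in both worlds and for every $r$,
$$E|E^*\psi_r(S^*-t)-G_0(r)|\lesssim\epsilon.\tag{14}$$

For i.i.d. Gumbel variables $\gamma_j$, we have $\psi_r(y)=P(\max_{j\ge1}(y_j+\delta\gamma_j)\le r+\delta\gamma_0)$. So Nazarov's inequality again gives $G_0'\lesssim\kappa$.

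**One coordinate dominates.** Let $\pi(y)$ be the probability vector proportional to $(e^{y_j/\delta})_{1\le j\le d}$. Take $y=S^*-t=U+V$ as in (4). Put $\pi=\pi(y)$, $\pi'=\pi(y-2\varepsilon_lD_l)$ and $u_j=\log(\pi_j'/\pi_j)$. Then
$$\langle\pi-\pi',\varepsilon_lD_l\rangle=\frac\delta2\sum_j\pi_j(e^{u_j}-1)u_j\gtrsim\frac1\delta\sum_{j,j'}\pi_j\pi_{j'}\min\{(D_{lj}-D_{lj'})^2,\delta^2\}.\tag{15}$$
Here we used $(e^u-1)u\gtrsim\min(u^2,1)$ and $\min((u-u')^2,1)\le2\min(u^2,1)+2\min(u'^2,1)$.

By (B) and the Paley–Zygmund inequality, $E\min\{(\xi_{lj}-\xi_{lj'})^2,1\}\gtrsim1$ for $j\ne j'$. Since $|c_l|\le\delta$, Hoeffding's inequality and (3) give a truncated form of the lower bracket (5):
$$\sum_l\min\{(D_{lj}-D_{lj'})^2,\delta^2\}\gtrsim n\quad\text{for all }j\ne j'.$$
This fails with probability at most $2n^{-20}+d^2e^{-n/(Cb^2)}\le n^{-10}$.

By symmetry of the signs, the expectations of the left side of (15) sum to $2E\langle\pi,V\rangle$. By Bernstein's inequality, this is at most $2E\|V\|_\infty\lesssim\sqrt{nL}+bL\lesssim\sqrt{nL}$. If $\max_j\pi_j<1/2$, then $\sum_{j\ne j'}\pi_j\pi_{j'}\ge1/2$. Hence
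$$P(\max_j\pi_j<1/2)\lesssim\delta\kappa=\epsilon.\tag{16}$$

Suppose that $\max_j\pi_j\ge1/2$. Then $\sum_je^{(y_j-r)/\delta}$ is at most 2 when $M(y)\le r$, and exceeds 1 otherwise. In either case,
$$|1\{M(y)\le r\}-\psi_r(y)|\lesssim\psi_{r+\delta}(y)-\psi_r(y).$$
By (14) and $G_0'\lesssim\kappa$, the right side has mean $O(\epsilon)$. Together with (14) and (16), this gives
$$E|P^*(M(S^*-t)\le r)-G_0(r)|\lesssim\epsilon$$
in both worlds. Theorem 2 follows. ∎

**Proof of the Corollary.** Let $r_i$ be the $(i/m)$-quantiles of $T$, for $0<i<m$. The Kolmogorov distance is at most $1/m$ plus the largest error over the rectangles $\{T\le r_i\}$ and $\{T<r_i\}$. Under (A), take $m=n$. Under (B), let $m\to\infty$ slowly.

If the distance is at most $x$, then $\hat c$ lies between the true $(1-\alpha-x)$- and $(1-\alpha+x)$-quantiles. Both proofs compare the law of $M(S-t)$ with a continuous $G_0$, so the atoms of $T$ have mass $O(\Delta_n)$ under (A) and $O(\epsilon)$ under (B). The coverage statements follow. ∎

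## 7. Proof of Theorem 3

**Part 1.** Let $X=Rg$, where $g\sim N(0,I_d)$ and $R\in\{1,2\}$ is independent of $g$, with $P(R=2)=p$. After standardization, (A) and (B) hold with an absolute $K$.

Let $\hat p$ be the sample frequency of $R=2$. Then
$$P_p(\max_jW_j\le t)=E_ph(\hat p),\qquad h(x)=\Phi\big(t/\sqrt{1+3x}\big)^d,$$
where $\Phi$ is the normal distribution function. Choose $t\asymp\sqrt{\log d}$ so that $h(1/2)=1/2$. The function $h$ is decreasing. The normal hazard rate at $z$ is at least $z$, so
$$h(1/2)-h(1/2+n^{-1/2})\gtrsim\vartheta:=\min\{1,\log d/\sqrt n\}.$$

Let $p$ range over $[1/2,\,1/2+1/(4\sqrt n)]$. The events $\{\hat p\le1/2\}$ and $\{\hat p\ge1/2+n^{-1/2}\}$ both have probability bounded below. Therefore
$$-\frac d{dp}E_ph(\hat p)=-\frac{n\operatorname{Cov}_p(h(\hat p),\hat p)}{p(1-p)}\gtrsim\sqrt n\,\vartheta.$$
So the target probabilities at the two endpoints differ by $\gtrsim\vartheta$. The two sample laws have Kullback–Leibler divergence at most $1/4$. Pinsker's inequality and Le Cam's two-point argument finish the proof.

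**Part 2.** Let $n^{1/3}\ll m\ll n^{1/2}$ and $d=4^m$. Index the coordinates by $j\le2^m$ and $I\subset\{1,\dots,m\}$. Put
$$X^{(j,I)}=g_j+1\{U\in I\}-|I|/n,$$
where the $g_j$ are i.i.d. standard normal and $U$ is independent and uniform on $\{1,\dots,n\}$. The coordinates are uniformly sub-Gaussian, with variances in $[1,5/4]$.

Let $n_a$ and $n_a^*$ count the value $U=a$ in the sample and in the resample. Then
$$\max W=\mathsf G+n^{-1/2}\sum_{a\le m}(n_a-1)_+,\qquad\max W^*=\mathsf G^*+n^{-1/2}\sum_{a\le m}(n_a^*-n_a)_+.$$
Here $\mathsf G$ is a maximum of $2^m$ independent standard normals. Unconditionally, $\mathsf G^*$ is such a maximum multiplied by $(n^{-1}\sum w_i^2)^{1/2}=1+O_P(n^{-1/2})$. As $m\ll\sqrt n$, both equal $\beta_m+O_P(m^{-1/2})$ for the same deterministic $\beta_m$.

The pairs $(n_a,n_a^*)$ are exchangeable, have bounded moments, and are asymptotically pairwise independent. Their limit is $(N,N^*)$, where $N\sim\mathrm{Poisson}(1)$ and $N^*\mid N\sim\mathrm{Poisson}(N)$. By Chebyshev's inequality, the two sums equal $m(c_0+o_P(1))$ and $m(c_1+o_P(1))$. Here $c_0=1/e$, and Stirling's bound and Cauchy–Schwarz give
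$$c_1=E\frac{N^{N+1}e^{-N}}{N!}\le E\sqrt{\frac N{2\pi}}\le\sqrt{\frac{1-1/e}{2\pi}}<\frac1e.$$

Take $r=\beta_m+(c_0+c_1)m/(2\sqrt n)$. Since $m/\sqrt n\gg m^{-1/2}$, we get $P(\max W\le r)\to0$, while $P^*(\max W^*\le r)\to1$ in probability. ∎
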